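\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\H{{\mathcal H}}
\def\X{{\mathcal X}}
\def\U{{\mathcal U}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\vt{\vartheta}
\def\Sp{\operatorname{Sp}}
\def\Im{\operatorname{Im}}
\def\col{\operatorname{col}}
\def\codim{\operatorname{codim}}
\def\be{\operatorname{b}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title[Theta divisors with points of high multiplicity]{The number of moduli of abelian varieties with a point of high multiplicity on the theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
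We bound the dimension of families of $g$-dimensional principally polarized abelian varieties with generic endomorphism ring $\Z$ whose theta divisors have a point of high multiplicity. A point of multiplicity at least four allows at most $O(g^{3/2}\sqrt{\log g})$ moduli. A point of multiplicity at least five allows at most $O(g\log^2g)$ moduli, and Jacobians show that this is optimal up to the logarithmic factor. The proof uses repeated degenerations of torus rank one and the Ax--Schanuel theorem.
\end{abstract}
\maketitle

\section{Introduction}
We write $\A_g$ for the moduli space of complex principally polarized abelian varieties (ppavs) of dimension $g$, so that $\dim\A_g=g(g+1)/2$. For a ppav $(A,\Theta)$ we put
$$
 S_m(A):=\{x\in A\mid \operatorname{mult}_x\Theta\ge m\}.
$$
Since the work of Andreotti and Mayer \cite{am} on the Schottky problem, a basic question about the theta divisor has been how restrictive it is to prescribe its singularities. We consider this question for a single singular point: how many moduli can $A$ have if $S_m(A)\ne\emptyset$?

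For $m=2$ one gets a divisor in $\A_g$. For $m=3$ one gets the locus $G_0$ studied by Grushevsky and Salvati Manni \cite{gsm}. It contains the locus $(\partial\theta)_{\rm null}$ where the gradient of an odd theta function vanishes at the origin, which has codimension at most $g$. For $m\ge4$ there are more equations than parameters, even at a point of order two, but the loci are still large. Indeed, it is shown in \cite{gsm} that the locus $(\partial^k\theta)_{\rm null}$, where some point of order two has multiplicity in $\{k+2,k+4,\dots\}$, has a component of codimension $gk+1-k(k+1)/2$. This component consists of products. The interesting components are the others, such as those containing the Jacobians. As in the work of Ciliberto and van der Geer \cite{cg}, it is thus natural to require that the very general member have endomorphism ring $\Z$.

Much is known about the multiplicities that can occur on an individual theta divisor, see \cite{el} and, for the present state of that problem, \cite{mp}. Less is known about the dimensions of the loci. One has $\codim G_0\ge3$ by \cite{cg}, and $(\partial\theta)_{\rm null}$ has codimension $g$ for $g\le5$ by \cite{gh}. To our knowledge, no bound of the form $(1-\epsilon)\dim\A_g$ has appeared in the literature for any fixed $m$.

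In this paper we show that these components are very small. Let $Z\subset\A_g$ be an irreducible subvariety that contains a ppav with endomorphism ring $\Z$, and suppose that $S_m(A)\ne\emptyset$ for all $A\in Z$. Our main result, theorem \ref{main}, is that
$$
 \dim Z\le C\,g^{3/2}\sqrt{\log g}\ \text{ if }m=4,\qquad
 \dim Z\le C\,g\log^2g\ \text{ if }m\ge5,
$$
with an absolute constant $C$. By the Riemann singularity theorem and Brill--Noether theory, every Jacobian of genus $g\ge m^2$ has $S_m\ne\emptyset$. Thus one point of multiplicity five already cuts the number of moduli down to that of Jacobians, up to a factor of order $\log^2g$.

We use degenerations to the boundary of the partial compactification, as in \cite{mu,cg,gsm}. In \cite{gsm} it had to be assumed that the loci meet this boundary. We first show that our families do so, with a limit family of the same kind, so that the degeneration can be repeated. Here we build on several known ideas: Ax--Schanuel is used as in \cite{acz}, loci isogenous to $\A_1\times\A_{g-1}$ as in \cite{gmst}, the passage to the cusp of $\A_1$ as in \cite{eg}, and the Chern forms of the Hodge bundle as in \cite{ks}.

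Each degeneration loses $y+1$ moduli, where $y$ is the number of parameters of the extension class $w$. To bound $y$ on average, we show that certain loci built from the singularities of $\Theta$ have two limits, which differ by a translation by $w$. If $y$ is large, this forces these loci to grow. Applied to tuples of double points with linearly dependent Hessians, this turns a few triple points into a very large singular locus. Applied to the tangencies of $\Theta$ with its translates, it then gives a contradiction.

\section{Notations}
For $\tau$ in the Siegel space $\H_g$ we let $X_\tau=\C^g/(\tau\Z^g+\Z^g)$, with $\Theta$ the zero locus of
$$
 \vt(\tau,z)=\sum_{n\in\Z^g}\exp\pi i({}^tn\tau n+2\,{}^tnz).
$$
The {\it Betti coordinates} of $z\in\C^g$ are the vectors $\xi,\eta\in\R^g$ with $z=\tau\xi+\eta$. We denote by $\col_k\tau$ the collection of the $kg-\binom k2$ independent entries in the first $k$ columns of $\tau$. We work on the level covers $\A_g(l)$, with $l$ divisible by $4$, so that $\vt$ defines a divisor on the universal family $\X_g(l)$. Subvarieties are closed, and $\widetilde V$ denotes the full preimage of a subvariety $V$ in the uniformizing space.

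A ppav $A$ is {\it Hodge generic} if its Hodge group is the whole symplectic group. Then $\operatorname{End}A=\Z$, and the cohomology class of any subvariety of $A^\nu$ is invariant under $\Sp(H_1(A,\R))$. An irreducible subvariety $Z\subset\A_g(l)$ is Hodge generic if one of its members is, and then so is the very general one. By \cite[Theorem 8.1.1]{acz}, this holds whenever $\dim Z\ge g$ and some member has endomorphism ring $\Z$.

A {\it generic member} of $Z$ is a point that is generic over a sufficiently large countable algebraically closed field of definition. Generic members are dense in the complex topology. Any two are conjugate under $\operatorname{Aut}\C$, so an algebro-geometric statement holds for one of them if and only if it holds for all.

We use two forms of the Ax--Schanuel theorem. The first is due to Ax \cite{ax}.

\smallskip\noindent
(AS1) {\it Let $V$ be a subvariety of an abelian variety $K$, let $\Lambda\subset\operatorname{Lie}K$ be an affine subspace, and let $U\subset\widetilde V\cap\Lambda$ be an irreducible analytic germ whose image lies in no translate of a proper abelian subvariety. Then $\dim U\le\dim V-\codim\Lambda$.}

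\smallskip
Let $A$ be simple of dimension $g$, let $V\subset A^r$ be irreducible, let $0\ne v\in\Z^r$, and let $\Lambda\subset\C^g$ be a linear subspace. Then at a general point $x\in V$ we have
\begin{equation}\label{tang}
 \dim(T_xV+v\otimes\Lambda)\ge\min(g,\ \dim V+\dim\Lambda).
\end{equation}
Indeed, $T_xV\cap(v\otimes\Lambda)$ is the tangent space to the smooth germ $\widetilde V\cap(x+v\otimes\Lambda)$, which lies in a translate of the simple abelian variety $vA$. By (AS1) its dimension is either zero or at most $\dim V+\dim\Lambda-g$.

\smallskip\noindent
(AS2) {\it Let $V$ be an irreducible subvariety of $\A_g(l)$ or of $\X_g(l)$, and let $x\in\widetilde V$ lie over a Hodge generic ppav. In the second case assume that $x$ is not torsion and that $V\to\A_g(l)$ is quasi-finite at $x$. Then every affine subspace $\Lambda\ni x$ with $\codim\Lambda\le\dim V$ meets $\widetilde V$ at $x$ in dimension $\dim V-\codim\Lambda$.}

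\smallskip
Indeed, by \cite{mpt} and \cite[Theorem 1.1]{gao}, a component of larger dimension would lie in a proper weakly special subvariety. The only positive-dimensional weakly special subvariety of $\A_g(l)$ through a Hodge generic point is $\A_g(l)$ itself, and the only proper weakly special subvarieties of $\X_g(l)$ dominating $\A_g(l)$ are torsion multisections.

\section{Hodge generic loci at the boundary of the partial compactification}
We first give a numerical criterion for Hodge genericity, which can be followed through a degeneration. Let $\overline\A$ be a smooth projective toroidal compactification of $\A_g(l)$, with $g\ge2$, and let $\lambda_i$ be the Chern classes of the Hodge bundle. For an irreducible subvariety $V\subset\overline\A$ with $\dim V\ge2g-1$ put
$$
 \lambda(V):=\int_V\lambda_g\lambda_{g-1}\lambda_1^{\dim V-2g+1}.
$$

\begin{lem}\label{lambda}
We have $\lambda(V)\ge0$. If $\col_2$ is a submersion at some smooth point of $\widetilde V\subset\H_g$, then $\lambda(V)>0$. If $\lambda(V)>0$, then $V$ meets $\A_g(l)$ and is Hodge generic.
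\end{lem}
\begin{proof}
The class $\lambda_g$ vanishes on the boundary \cite{cmop}, so we may assume that $V$ meets $\A_g(l)$. Then $\lambda(V)$ is computed by integrating the Chern forms of the Hodge metric, see \cite[5.23]{cks} and \cite[\S5]{ko}. The form representing $\lambda_1$ is K\"ahler. Let $\Omega$ be the form representing $\lambda_g\lambda_{g-1}$.

Embed $\H_g$ into the Lagrangian Grassmannian of $(\C^{2g},\langle\,,\rangle)$ by $\tau\mapsto F_\tau=\{(a,\tau a)\mid a\in\C^g\}$. For an isotropic plane $\Pi$ let $\Gamma_\Pi=\{F\supset\Pi\}$. It has codimension $2g-1$, and its class is $c_gc_{g-1}$ of the dual of the tautological bundle. The form representing this class that is invariant under the compact symplectic group is the average of the currents $\Gamma_\Pi$. Hence it is nonnegative on every complex tangent $(2g-1)$-plane at $F$, and positive exactly on those transversal to $\Gamma_\Pi$ for some $\Pi\subset F$. At the base point this form equals $\Omega$, since curvature changes sign on passing to the compact dual. The real symplectic group preserves $\Omega$ and permutes the $\Gamma_\Pi$, so the same description of $\Omega$ holds on all of $\H_g$.

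Thus $\lambda(V)\ge0$, with strict inequality if and only if $\widetilde V$ meets some $\Gamma_\Pi$ transversally at a smooth point. The fibers of $\col_2$ are of the form $\Gamma_\Pi\cap\H_g$, which gives the second statement.

Suppose now that there is such a point, and let $\mathfrak g\subset\mathfrak{sp}_{2g}$ be the complex Lie algebra of the generic Hodge group on the branch of $\widetilde V$ through it. For each $\tau$ on this branch, $\mathfrak g$ contains an element acting as the identity on $F_\tau$. So a $\mathfrak g$-invariant homogeneous polynomial of positive degree on $\C^{2g}\times\C^{2g}$ vanishes on $F_\tau\times F_\tau$. By transversality these spaces fill an open subset of the irreducible quadric $\langle a,a'\rangle=0$, and thus the polynomial is divisible by $\langle a,a'\rangle$. By induction it is a constant times a power of $\langle a,a'\rangle$. Apply this to $\operatorname{tr}(p(a^2)\,a'^2)$, where $p$ is a $\mathfrak g$-equivariant projection of $\mathfrak{sp}_{2g}=\operatorname{Sym}^2\C^{2g}$ onto $\mathfrak g$. We see that $p$ is a scalar, so $\mathfrak g=\mathfrak{sp}_{2g}$.
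\end{proof}

By an {\it $m$-family} we mean a Hodge generic subvariety $Z\subset\A_g(l)$, for some $l$, together with $\alpha,\beta\in l^{-1}\Z^g$ such that $\tau\alpha+\beta\in S_m(X_\tau)$ for all $\tau\in\widetilde Z$.

\begin{prop}\label{torsion}
Let $Z\subset\A_g(l)$ be Hodge generic with $\dim Z\ge3g$, and let $S_m(A)\ne\emptyset$ for all $A\in Z$. Then there is an $m$-family in genus $g$ of dimension at least $\dim Z-g$.
\end{prop}
\begin{proof}
Choose an irreducible $V\subset\X_g(l)$ that consists of points of multiplicity at least $m$ and maps generically finitely onto $Z$. If its very general point $(\tau_0,\tau_0\alpha_0+\beta_0)$, where $\alpha_0,\beta_0\in\R^g$, is torsion, it suffices to raise the level. Otherwise consider the holomorphic maps
$$
 f_{\alpha,\beta}:\widetilde V\to\C^{3g-1},\qquad(\tau,z)\mapsto(z-\tau\alpha-\beta,\ \col_2\tau).
$$
By (AS2) the fiber of $f_{\alpha_0,\beta_0}$ has codimension $3g-1$ at our point. Proper intersections persist under small perturbations, so for all $(\alpha,\beta)$ near $(\alpha_0,\beta_0)$ the image of $f_{\alpha,\beta}$ contains a neighborhood of $(0,\col_2\tau_0)$. Take $\alpha,\beta$ rational and raise the level. The locus where the section $\tau\alpha+\beta$ meets $V$ then has a component $Z_1$ for which $\col_2(\widetilde Z_1)$ has positive measure. We have $\dim Z_1\ge\dim Z-g$, and $Z_1$ is Hodge generic by Sard's theorem and lemma \ref{lambda}.
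\end{proof}

We write
$$
 \tau=\begin{pmatrix}t&{}^tw\\ w&\tau'\end{pmatrix},\qquad z=(z_1,z'),
$$
so that the Fourier--Jacobi expansion reads
\begin{equation}\label{fj}
 \vt(\tau,z)=\sum_{j\in\Z}e^{\pi i(j^2t+2jz_1)}\,\vt(\tau',z'+jw).
\end{equation}
We say that a sequence $\tau_n$ {\it degenerates to $(\tau',w)$} if $\Im t_n\to\infty$, $\tau'_n\to\tau'$ and $w_n\to w$.

\begin{prop}\label{step}
Let $Z\subset\A_g(l)$ be an $m$-family with $m\ge4$, $g\ge4$ and $\dim Z\ge3g-3$. After a change of the symplectic basis, there are an integer $y\ge0$ and an $m$-family $Z'\subset\A_{g-1}(l)$ of dimension $\dim Z-1-y$ with the following property. Every generic member $B=X_{\tau'}$ of $Z'$ contains an irreducible subvariety $Y$ of dimension $y$ such that
\begin{enumerate}
\item[(i)] for each $w\in\widetilde Y$, some sequence of generic members $\tau_n\in\widetilde Z$ degenerates to $(\tau',w)$;
\item[(ii)] a translate of $Y$ lies in $S_{m-2}(B)$.
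\end{enumerate}
\end{prop}
\begin{proof}
By (AS2) the map $\col_3$ is a submersion on a nonempty open subset of $\widetilde Z$. The primitive vectors $b\in\Z^g$ with ${}^tb\alpha\in\Z$ have a dense set of directions. So this open subset contains a point $\tau_0$ whose first column has rational real part $a$, and imaginary part a positive multiple of such a $b$. Let $R$ be a rational symmetric matrix with first column $a$, and define
$$
 \varphi:\H_1\times\H_{g-1}\to\H_g,\qquad
 \varphi(s,\rho)=R+s\,b\,{}^tb+\begin{pmatrix}0&0\\0&\rho\end{pmatrix}.
$$
Then $\tau_0=\varphi(s_0,\rho_0)$, where $\Im\rho_0$ is the Schur complement of the first entry of $\Im\tau_0$. The map $\varphi$ is the block diagonal embedding followed by a rational symplectic transformation. So for a suitable $l'$ it induces a morphism $\A_1(l')\times\A_{g-1}(l')\to\A_g(l)$.

The preimage of $Z$ is smooth at $(s_0,\rho_0)$, and $(s,\col_2\rho)$ is a submersion on it there. Take the closure of its component through this point in the product of the compactifications. This closure is flat over the complete modular curve, so $\lambda$ (for genus $g-1$) takes the same value on all the fibers, considered as cycles. By lemma \ref{lambda} this value is positive over $s_0$. By the same lemma, the fiber over the cusp $i\infty$ contains a Hodge generic point $\rho_\infty$ of the interior. We get points $\varphi(s_n,\rho_n)\in\widetilde Z$ with $\Im s_n\to\infty$ and $\rho_n\to\rho_\infty$.

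Now act by an element of ${\rm GL}(g,\Z)$ taking $b$ to the first basis vector $e_1$. Then $\alpha_1$ becomes an integer, and we may assume $\alpha_1=0$. Our sequence now degenerates to a pair $(\tau'_\infty,w_\infty)$, and $X_{\tau'_\infty}$ is isogenous to $X_{\rho_\infty}$, hence Hodge generic.

In the partial compactification of $\A_g(l)$, cf.\ \cite{mu}, the functions $(e^{2\pi it/l},w,\tau')$ are local coordinates along a boundary divisor, which is an abelian scheme over $\A_{g-1}(l)$. Let $D$ be a component through $(\tau'_\infty,w_\infty)$ of the intersection of this divisor with the closure of $Z$, so that $\dim D=\dim Z-1$. Its image $Z'\subset\A_{g-1}(l)$ is Hodge generic. Let $Y$ be the image in $B$ of a component of the fiber of $D$ over $B$. This gives the dimension statement and (i).

Finally, the marked point has coordinates $({}^tw_n\alpha'+\beta_1,\ \tau'_n\alpha'+\beta')$, which converge. Put $\partial=(2\pi i)^{-1}\partial/\partial z_1$. By (\ref{fj}) we have, locally uniformly in $z$,
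$$
 \vt(\tau_n,z)\to\vt(\tau',z'),\qquad
 e^{-\pi i(t_n+2z_1)}\,\partial(\partial+1)\vt(\tau_n,z)\to2\vt(\tau',z'+w).
$$
Thus $\tau'\alpha'+\beta'\in S_m(B)$ and $\tau'\alpha'+\beta'+w\in S_{m-2}(B)$.
\end{proof}

\section{Double points with dependent Hessians}
In this section $A=X_\tau$ is Hodge generic of dimension $g$. We begin with the lemma that will make our loci grow.

\begin{lem}\label{diff}
Let $\U\subset A^r$ be closed, let $0\ne v\in\Z^r$, and let $w$ be a very general point of an irreducible subvariety $Y\subset A$. Let $W$ be a component of $\U\cap(\U+vw)$. Then some component of $\U$ contains a translate of $W$ and has dimension at least
$$
 \dim W+\tfrac12\min(\dim Y,\ g-\dim W).
$$
\end{lem}
\begin{proof}
Take a component of $\{(u,w)\in\U\times Y\mid u-vw\in\U\}$ containing $W\times\{w\}$. It dominates $Y$, and a general point of $W$ gives a general point of it. Let $U_1,U_2\subset\U$ be its images under $u$ and $u-vw$. At such a point $TU_1\cap TU_2\supset TW$ and $TU_1+TU_2\supset TW+v\otimes T_wY$. By (\ref{tang}),
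$$
 \dim U_1+\dim U_2\ge\dim W+\min(g,\dim W+\dim Y).\qedhere
$$
\end{proof}

We need a measure of the size of a subvariety $V\subset A^\nu$ that takes all its projections into account. Regard $\Q^\nu$ as the space of linear forms in $x_1,\dots,x_\nu\in A$. For a subspace $L\subset\Q^\nu$, a basis of $L\cap\Z^\nu$ defines a projection $\pi_L:A^\nu\to A^{\dim L}$, whose fibers we identify with $A^{\nu-\dim L}$ by completing the basis. For irreducible $V$ put $\delta(L)=\dim\pi_L(V)$. We say that $V$ is {\it $k$-spread} if
$$
 \delta(L)\ge k\dim L\quad\text{for all }L\subset\Q^\nu.
$$
A closed set is $k$-spread if one of its components is. For $\nu=1$ this just means $\dim V\ge k$. If the very general member of an algebraic family is not $k$-spread, this is witnessed by finitely many $L$, so the general member is not $k$-spread either.

The very general fiber of $\pi_L|_V$ is $k$-spread if and only if $\delta(L')-\delta(L)\ge k\dim(L'/L)$ for all $L'\supset L$. Since $\delta(L)$ is the rank of $L\otimes T^*A\to T^*_xV$ at a general point, we have
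\begin{equation}\label{sub}
 \delta(L')\ge\delta(L'\cap L)+\delta(L'+L)-\delta(L).
\end{equation}
In particular, $V$ is $k$-spread if both $\pi_L(V)$ and the very general fiber are.

For $c\in\C^g$ let $G_c$ be the quotient of $\C\times\C^g$ by the translations $(z_0,z)\mapsto(z_0+{}^tnc+n_0,\ z+\tau n+n')$, for $n,n'\in\Z^g$ and $n_0\in\Z$. This is a $\C^*$-bundle over $A$ with fiber coordinate $e^{2\pi iz_0}$, and the function
$$
 F_c(z_0,z):=\vt(\tau,z)+e^{2\pi iz_0}\vt(\tau,z+c)
$$
defines a divisor on it. Up to adding an affine function of $z$ to $z_0$, these data depend only on the point $c\in A$, and they form an algebraic family. For a closed set $V\subset G_c\times A^{\nu-1}$ we denote by $V^0\subset A^\nu$ the intersection of its closure in the associated ${\mathbb P}^1$-bundle with the zero section.

Put $\chi=e^{2\pi i(z_0-{}^t\xi c)}:G_c\to\C^*$. Let $\be_k:A^\nu\to{\mathbb T}=(\R/\Z)^{2k\nu}$ be given by the Betti coordinates $\xi_1,\eta_1,\dots,\xi_k,\eta_k$ on each factor. Let $\Phi_k:(\C^g)^\nu\to\C^{k\nu}$ be given on each factor by the first $k$ of a fixed system of linear coordinates orthonormal for the polarization. Denote by $\Psi_k$ the pullback under $\Phi_k$ of the standard volume form, and by $\omega$ the flat K\"ahler form of the product polarization. For irreducible $V\subset A^\nu$ the number
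$$
 I_k(V):=\int_V\Psi_k\wedge\omega^{\dim V-k\nu},
$$
taken to be zero if $\dim V<k\nu$, is nonnegative. It is positive if and only if $\Phi_k$ is generically a submersion on $\widetilde V$.

\begin{lem}\label{spread}
{\rm(i)} A closed set $V\subset A^\nu$ is $k$-spread if and only if $\be_k(V)={\mathbb T}$. For irreducible $V$ this is also equivalent to $I_k(V)>0$.

{\rm(ii)} For a closed set $V\subset G_c\times A^{\nu-1}$, the set $V^0$ is $k$-spread if and only if $(\chi,\be_k):V\to\C^*\times{\mathbb T}$ is onto.
\end{lem}
\begin{proof}
(i) Let $V$ be irreducible and $k$-spread, and let $U$ be the germ of the fiber of $\Phi_k|_{\widetilde V}$ at a very general point $x$. Since $\operatorname{End}A=\Z$, the smallest translate of an abelian subvariety containing $U$ is $x+\ker\pi_L$ for some $L$. Applying (AS1) there gives
$$
 \dim U\le\dim V-\delta(L)-k(\nu-\dim L)\le\dim V-k\nu,
$$
so $I_k(V)>0$.

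Suppose that $I_k(V)>0$. Some element of $\Sp(H_1(A,\R))$ takes $\Psi_k$ to $\be_k^*\mu$, for a volume form $\mu$ on ${\mathbb T}$, and it fixes $\omega$ and the class of $V$. Hence $\be_k^*\mu$ is nonzero in the cohomology of $V$, and $\be_k(V)={\mathbb T}$.

If $\be_k(V)={\mathbb T}$, then $\be_k(V_1)$ has positive measure for some component $V_1$ of $V$. The same then holds for each $\pi_L(V_1)$, so $2\dim\pi_L(V_1)\ge2k\dim L$.

(ii) If the map is onto, then letting $\chi\to0$ gives $\be_k(V^0)={\mathbb T}$. For the converse we may take $V$ irreducible. The map $\chi$ extends to a smooth trivialization of the ${\mathbb P}^1$-bundle. Pull back the top class of ${\mathbb P}^1\times{\mathbb T}$ to the closure of $V$ and integrate it against the appropriate power of $\omega$. Up to sign, the result is the sum of $I_k$ over the components of $V^0$, with positive multiplicities. This is nonzero, so the map is onto.
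\end{proof}

For $x\in S_2(A)$ let $H(x)$ be the Hessian of $\vt$ at $x$. It is a quadratic form on $\C^g$ with values in ${\mathcal O}(\Theta)$. We define
$$
 \Sigma_\nu(A):=\{x\in S_2(A)^\nu\mid H(x_1),\dots,H(x_\nu)\text{ are linearly dependent}\}.
$$
Thus $\Sigma_1=S_3$. If $\Sigma_\nu$ is $k$-spread, then $\dim S_2\ge k$, and so $\Sigma_{\nu+1}\supset\Sigma_\nu\times S_2$ is $k$-spread as well.

\begin{lem}\label{elim}
Let $W\subset S_2(A)^\nu$ be irreducible and $k$-spread. Suppose that on $W$ the forms $H(x_1),\dots,H(x_\nu)$ are linearly dependent modulo a fixed space $P$ of quadratic forms, with $\dim P\le k$. Then $\Sigma_\nu(A)$ is $(k-\dim P)$-spread.
\end{lem}
\begin{proof}
We use induction on $\dim P$. On a suitable resolution of $W$ there is a line subbundle ${\mathcal L}\subset\bigoplus x_j^*{\mathcal O}(-\Theta)$ that the Hessians map into $P\otimes{\mathcal O}$. A hyperplane $P'\subset P$ gives a section of ${\mathcal L}^{-1}$, at whose zeros the Hessians are dependent modulo $P'$. If the section is identically zero we are done.

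Otherwise let $D$ be its divisor. Some projection ${\mathcal L}\to x_j^*{\mathcal O}(-\Theta)$ is nonzero, so $D-x_j^*\Theta$ is linearly equivalent to an effective divisor. With $d=\dim W-1-(k-1)\nu$ we get
$$
 \int_D\Psi_{k-1}\wedge\omega^d\ \ge\ \int_Wx_j^*c_1(\Theta)\wedge\Psi_{k-1}\wedge\omega^d\ >\ 0,
$$
because $\Phi_k$ is generically a submersion on $\widetilde W$. By lemma \ref{spread} the image of some component of $D$ is $(k-1)$-spread, and we apply the inductive assumption to it.
\end{proof}

From now on $\Sigma$ denotes either $S_2$ (with $\nu=1$) or one of the $\Sigma_\nu$. We associate to it a closed set $\V(A,c)\subset G_c\times A^{\nu-1}$. For $\Sigma=S_2$ this is the set $\{F_c=dF_c=0\}$. For $\Sigma=\Sigma_\nu$ it is the set of tuples $((z_0,z),x_2,\dots,x_\nu)$ such that
\begin{itemize}
\item $F_c=dF_c=0$ at $(z_0,z)$, and $x_2,\dots,x_\nu\in S_2(A)$;
\item the Hessian of $F_c$ at $(z_0,z)$ and $H(x_2),\dots,H(x_\nu)$ are linearly dependent as forms on $\C\times\C^g$.
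\end{itemize}
We call $c\in A$ {\it $k$-good} if $\V(A,c)^0$ is $k$-spread, and denote by $T_k(A)$ the Zariski closure of the set of $k$-good points. The very general point of each component of $T_k(A)$ is $k$-good. If $\Sigma(A)$ is $k$-spread, then $0\in T_k(A)$, since $\V(A,0)\supset\C^*\times\Sigma(A)$.

\begin{lem}\label{tangency}
Let $\Sigma=S_2$. If $\dim T_k(A)\ge g-k$, then $2\dim S_2(A)\ge g+k$.
\end{lem}
\begin{proof}
Let $T$ be a component of $T_k(A)$ of dimension at least $g-k$. Choose an irreducible subvariety $\W$ of $\bigcup_{c\in T}\V(A,c)$, dominating $T$, whose very general fiber has image $V_c\subset A$ of dimension at least $k$. On $\W$ we have
$$
 \vt(z)=\vt(z+c)=0,\qquad d\vt(z)=-e^{2\pi iz_0}d\vt(z+c).
$$
Differentiating the first two equations along $\W$, we see that at a general point $d\vt(z)$ vanishes on both $T_zV_c$ and $T_cT$. By (\ref{tang}) these span $\C^g$. So $z$ and $z+c$ lie in $S_2$, that is, $V_c\subset S_2\cap(S_2-c)$. Now apply lemma \ref{diff} with $Y=T$.
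\end{proof}

\section{Growth of the loci under degeneration}
In this section $Z,Z',y$ and $Y\subset B=X_{\tau'}$ are as in proposition \ref{step}, and $A$ is a generic member of $Z$. For $w\in\widetilde Y$ we fix generic members $A_n=X_{\tau_n}$ degenerating to $(\tau',w)$. Any assumption made below on $A$ then holds for all $A_n$. We pass to subsequences freely.

We say that a sequence $z_n=(z_{n,1},z'_n)\in\C^g$ has {\it position} $p\in\R$ and {\it limit} $z'$ if $z_{n,1}-pt_n$ is bounded and $z_n'\to z'$. Positions and limits are additive. The sequence $z_n-\tau_ne_1$ represents the same points of $A_n$, but has position $p-1$ and limit $z'-w$. By (\ref{fj}) we have, locally uniformly in $u=(u_1,u')$,
\begin{align}
 \vt(\tau_n,z_n+u)&\to\vt(\tau',z'+u')&&\text{if }|p|<1/2,\label{inside}\\
 \vt(\tau_n,z_n+u)&\to F_w(z_0+u_1,z'+u')&&\text{if }z_{n,1}+t_n/2\to z_0.\label{wall}
\end{align}
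We will use the following observation repeatedly.

\smallskip\noindent
$(*)$ {\it Let $V_n\subset A_n^\nu$ be $k$-spread, with $k\ge1$, and let $p\in\R^\nu$. The limits of the sequences in $\widetilde V_n$ with position $p$ form a subset of $B^\nu$ whose Zariski closure is $(k-1)$-spread.}

\smallskip
Indeed, by lemma \ref{spread} we can choose points of $\widetilde V_n$ whose $j$-th entry has $(\xi_1,\eta_1)=(p_j,0)$, has the next $k-1$ pairs of Betti coordinates equal to any given constants, and has the remaining ones in $[0,1]$. A subsequence has position $p$ and some limit $x'$. The first $k-1$ pairs of Betti coordinates of $x'_j-p_jw$ are the given constants, so lemma \ref{spread} applies on $B$.

\begin{prop}\label{grow}
Suppose that $\Sigma(A)$ is $k$-spread, with $k\ge1$, and put $d=\dim T_k(A)$. Then $\Sigma(B)$ is $(k-1)$-spread, and
$$
 \dim T_{k-1}(B)\ge d-1+\tfrac12\min(y,\ g-d).
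$$
\end{prop}
\begin{proof}
By (\ref{inside}), the limit of a sequence in $\Sigma(A_n)$ with all positions in $(-1/2,1/2)$ lies in $\Sigma(B)$. So the first statement follows from $(*)$.

Suppose that $d=0$. Choose points of $\Sigma(A_n)$ as in the proof of $(*)$ with $p=0$, except that for the first entry we require $t_n\xi_1+\eta_1=-t_n/2+\zeta$, where $\zeta\in\C$ is any constant. By (\ref{inside}) and (\ref{wall}) the limit is a point of $\V(B,w)$. Its value of $\chi$ is $e^{2\pi i\zeta}$ times a factor depending only on $(\tau',w)$. Thus $(\chi,\be_{k-1})$ is onto on $\V(B,w)$, and $w$ is $(k-1)$-good by lemma \ref{spread}(ii). So $Y\subset T_{k-1}(B)$, which suffices.

Suppose that $d\ge1$. Consider a sequence $c_n$ in $T_k(A_n)$ with position $1/2$ and limit $c'$. By $(*)$ the Zariski closure of the set of such $c'$ has dimension at least $d-1$. We claim that both $c'$ and $c'-w$ are $(k-1)$-good.

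After a perturbation tending to zero we may assume that all $c_n$ are $k$-good. By lemma \ref{spread}(ii) we can choose points of $\V(A_n,c_n)$ with Betti coordinates as in the proof of $(*)$, for $p=(-1/4,0,\dots,0)$, and with $z_0-{}^t\xi'c'_n$ equal to any given constant $\zeta$. Here $\xi=(\xi_1,\xi')$ refers to the first entry $z_n$. Then $z_0$ is bounded, while $z_n$ and $z_n+c_n$ have positions $-1/4$ and $1/4$. By (\ref{inside}), near these points $F_{c_n}$ converges to the function $F_{c'}$ of $B$. So the limits lie in $\V(B,c')$, and they attain every value of $(\chi,\be_{k-1})$. Thus $c'$ is $(k-1)$-good. The same argument with $c_n-\tau_ne_1$ and $p=(1/4,0,\dots,0)$ shows that $c'-w$ is $(k-1)$-good.

Hence $T_{k-1}(B)\cap(T_{k-1}(B)+w)$ has dimension at least $d-1$ for every $w\in Y$, and lemma \ref{diff} gives the result.
\end{proof}

The same mechanism applies to projections of $\Sigma_\nu$. We say that an irreducible subvariety $V\subset A^\nu$ has {\it type $(L,a,b)$} if $\pi_L(V)$ is $a$-spread and the very general fiber of $\pi_L|_V$ is $b$-spread.

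\begin{prop}\label{block}
Let $L\subset\Q^\nu$ have dimension $r$, and suppose that it is not spanned by a subset of the coordinates. Let $V\subset\Sigma_\nu(A)$ have type $(L,a,b)$, with $a,b\ge1$, and put $e=\dim\pi_L(V)-r$. Then there is $V'\subset\Sigma_\nu(B)$ of type $(L,a-1,b-1)$ with
$$
 \dim\pi_L(V')\ge e+\tfrac12\min\big(y,\ \max(g-1-e,0)\big).
$$
\end{prop}
\begin{proof}
Some coordinate $x_j$ occurs in a form in $L$ but does not belong to $L$. Write $\pi_L$ also for the corresponding map $\R^\nu\to\R^r$. Then $v=\pi_L(e_j)\in\Z^r$ is nonzero, and there is $f\in\ker\pi_L$ with $f_j=1$. For small $\epsilon>0$ the vector $p=(e_j-\epsilon f)/2$ lies in $(-1/2,1/2)^\nu$, and $\pi_L(\pm p)=\pm v/2$.

Let $\U\subset B^r$ be the Zariski closure of the set of points over which the fiber of $\pi_L$ on $\Sigma_\nu(B)$ is $(b-1)$-spread. Let $V_n\subset\Sigma_\nu(A_n)$ be conjugates of $V$, and put $U_n=\pi_L(V_n)$. Let $E\subset B^r$ be the Zariski closure of the set of limits $u'$ of sequences $u_n\in\widetilde U_n$ with position $v/2$.

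We may perturb such $u_n$ to be very general, and apply $(*)$ to the fibers of $V_n$ over $u_n$. We choose the positions of the fiber coordinates so that the resulting points of $\widetilde V_n$ have position $p$. Their limits lie in $\Sigma_\nu(B)$, and so $u'\in\U$. Using instead the representatives $u_n-v\otimes\tau_ne_1$ and the position $-p$, we get $u'-vw\in\U$. Therefore $E\subset\U\cap(\U+vw)$.

By $(*)$ some component $E_0$ of $E$ is $(a-1)$-spread. We claim that $\dim E_0\ge e$. The analytic sets $\widetilde U_n-\frac12v\otimes t_ne_1$ have pure dimension $e+r$. They have an accumulation point $o$ that lies over $E_0$ and over no other component of $E$. Near $o$, all their accumulation points lie in $\C^r\times\widetilde E_0$. If $\dim E_0<e$, take an affine subspace of codimension $e+r-1$ that meets $\C^r\times\widetilde E_0$ in the isolated point $o$. Its parallels through points of our sets tending to $o$ meet these sets in positive dimension. These intersections reach a fixed small sphere around $o$, and passing to the limit gives a contradiction.

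By lemma \ref{diff}, some component of $\U$ contains a translate of $E_0$, for very general $w$, and has the required dimension. It is thus $(a-1)$-spread, and the fiber of $\Sigma_\nu(B)$ over its very general point is $(b-1)$-spread. We take for $V'$ a suitable component of its preimage in $\Sigma_\nu(B)$.
\end{proof}

\section{Dimensions of the loci with points of high multiplicity}
We now apply proposition \ref{step} repeatedly to an $m$-family $Z_0$ in genus $g$. We get $m$-families $Z_0,\dots,Z_q$ in genera $g_i=g-i$, with generic members $A_i$, and numbers $0\le y_i\le g$ such that
\begin{equation}\label{tower}
 \dim Z_i=\dim Z_{i-1}-1-y_i,\qquad\dim S_{m-2}(A_i)\ge y_i.
\end{equation}
We assume $q\le g/4$, and put $N=\lceil\log_2g\rceil$ and $y(i,j)=y_{i+1}+\dots+y_j$.

Suppose that $\Sigma(A_{i_0})$ is $k$-spread, and put $k_i=k-(i-i_0)$. Let $\kappa_i$ be the codimension of $T_{k_i}(A_i)$ in $A_i$. As long as $k_i\ge0$, proposition \ref{grow} says that $\Sigma(A_i)$ is $k_i$-spread and that
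\begin{equation}\label{kappa}
 \kappa_i\le\kappa_{i-1}-\tfrac12\min(y_i,\kappa_{i-1}).
\end{equation}

\begin{lem}\label{window}
If $\dim S_2(A_i)\ge j-i+1$, then $y(i,j)\le10Ng$.
\end{lem}
\begin{proof}
By proposition \ref{grow}, the codimension $\gamma_n\ge1$ of $S_2(A_n)$ is non-increasing for $i\le n\le j$. Divide this interval into stages. A stage starting at $n_0$, with $\gamma=\gamma_{n_0}$, ends at the first $n_1$ with $\gamma_{n_1}\le\gamma/2$, or at $n_1=j$ if there is none. There are at most $N$ stages after the first.

Within a stage we use (\ref{kappa}) for $\Sigma=S_2$ and $k_n=g_n-\gamma\ge1$. By lemma \ref{tangency} we have $\kappa_n>k_n$ for $n_0\le n<n_1$. Among the steps $n_0<n<n_1$, those with $y_n\le\kappa_{n-1}$ contribute at most $2g$ to $y(i,j)$ in total. Each of the others contributes at most $g$ and at least halves $\kappa$. In the first stage there are thus at most $N$ of them. In a later stage $\gamma\le g/2$ and $k_n\ge g/4$, so there are at most two. The last step of a stage contributes at most $g$. Altogether $y(i,j)\le(N+3)g+5Ng$.
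\end{proof}

\begin{lem}\label{double}
Let $1\le\nu\le N$ and $\sigma\ge2N$ be integers such that $E:=8(N+1)\sigma\le3g/4$. Let $i=i_0<i_1<\dots<i_{2\nu}\le j\le i+\sigma/2$, with $y(i_{n-1},i_n)\ge E$ for each $n$. If $\Sigma_\nu(A_i)$ is $\sigma$-spread, then $\Sigma_{\nu+1}(A_j)$ is $2\sigma$-spread.
\end{lem}
\begin{proof}
We call the intervals $(i_{n-1},i_n]$ blocks. We denote by $s\le\sigma/2$ the number of steps made since $i$.

Suppose that we apply (\ref{kappa}) throughout a block, or proposition \ref{block} throughout a block with $\dim L\le N$. At the end of the block the corresponding locus $T_k$ or $\pi_L(V)$ then has dimension at least
\begin{equation}\label{gain}
 E/2-N\sigma/2>3\sigma(N+1).
\end{equation}
Indeed, each step loses at most $N$ dimensions. It also either gains half the current value of $y$, or else results in a dimension of at least $3g/8-1\ge E/2-1$.

We prove by induction on $\mu\le\nu$ that the conclusion holds whenever $\Sigma_\mu$ is $(\sigma-s)$-spread at the start of a block and at least $2\mu$ blocks remain. The case $\mu=\nu$, $s=0$ is the lemma.

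\smallskip
{\it Step 1: adding a point.} Apply (\ref{kappa}) with $\Sigma=\Sigma_\mu$ through one block, and put $k=\sigma-s$ at its end. We get a component $T$ of $T_k$ of dimension greater than $3\sigma(N+1)$. Choose an irreducible $\W\subset\bigcup_{c\in T}\V(A_{i+s},c)$ such that $\W_c^0$ is $k$-spread for very general $c\in T$. Let $V$ be the closure of its image under
$$
 (x_0,x_1,x_2,\dots,x_\mu)=(z+c,z,x_2,\dots,x_\mu).
$$
The form $x_0-x_1$ maps $V$ onto $T$ with $k$-spread very general fiber, so $V$ is $k$-spread.

If $H(x_2),\dots,H(x_\mu)$ are dependent on $V$, then $\mu\ge2$ and $\Sigma_{\mu-1}$ is $k$-spread, and we use the inductive assumption. Otherwise, at a general point of $\W$ the Hessian of $F_c$ is a combination of these forms, and so has no terms $dz_0\,dz$. Hence $d\vt(z+c)=0$, and then also $d\vt(z)=0$. Thus $V\subset\Sigma_{\mu+1}$, and at a general point
\begin{equation}\label{rel}
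 H(x_1)+e^{2\pi iz_0}H(x_0)\in\langle H(x_2),\dots,H(x_\mu)\rangle.
\end{equation}
Choose $L\subset\Q^{\mu+1}$ minimizing $\delta(L)-3\sigma\dim L$. Then $V$ has type $(L,\sigma-s,3\sigma)$. Comparing with the zero subspace gives $\delta(L)\le3\sigma(N+1)<\dim T$, so $x_0-x_1\notin L$.

\smallskip
{\it Step 2: shrinking $L$.} Suppose that we have $V\subset\Sigma_{\mu+1}$ of type $(L,\sigma-s,3\sigma-s)$, and that $L$ is not spanned by coordinates. Apply proposition \ref{block} through the next block. This gives a new $V$ of such a type, for the new $s$, and now $\delta(L)>3\sigma\dim L$ by (\ref{gain}). So a subspace $L_1\subset L$ minimizing $\delta(L_1)-3\sigma\dim L_1$ is different from $L$. By (\ref{sub}), $V$ has type $(L_1,\sigma-s,3\sigma-s)$. We replace $L$ by $L_1$ and repeat.

The process stops when $L$ is spanned by the coordinates in some set $I$, possibly empty. If $r$ blocks have been used, including the one in step 1, then $|I|\le\mu+1-r$. In particular $r\le\mu+1\le2\mu$, so there are enough blocks.

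\smallskip
{\it Step 3: removing the points in $I$.} Suppose first that $r\ge2$ and that the $H(x_n)$, $n\in I$, are dependent on $V$. Then $\Sigma_{|I|}$ is $(\sigma-s)$-spread, $|I|<\mu$, and at least $2\mu-r\ge2|I|$ blocks remain. We use the inductive assumption.

In the remaining cases, let $W$ be a component of a very general fiber of $\pi_L|_V$. Let $P$ be the span of the $H(x_n)$, $n\in I$, which is constant on $W$. The other Hessians are dependent modulo $P$. For $r\ge2$ this holds because $V\subset\Sigma_{\mu+1}$ while the $H(x_n)$, $n\in I$, are independent. For $r=1$ it follows from (\ref{rel}), since $0$ and $1$ are not both in $I$. By lemma \ref{elim}, $\Sigma_{\mu+1-|I|}$ is $(3\sigma-s-N)$-spread, and hence so is $\Sigma_{\nu+1}$. Continuing to $A_j$ by proposition \ref{grow} finishes the proof, as $3\sigma-\sigma/2-N\ge2\sigma$.
\end{proof}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $g\ge2$, and let $Z\subset\A_g$ be an irreducible subvariety containing a ppav with endomorphism ring $\Z$. Suppose that the theta divisor of every member of $Z$ has a point of multiplicity at least $m$. Then
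$$
 \dim Z\le
 \begin{cases}C\,g^{3/2}\sqrt{\log g}&\text{if }m=4,\\ C\,g\log^2g&\text{if }m\ge5.\end{cases}
$$
\end{thm}
\begin{proof}
We may assume that $g$ is large and that $\dim Z\ge3g$. Then $Z$ is Hodge generic, and by proposition \ref{torsion} it is enough to bound the dimension of an $m$-family $Z_0$. Construct $Z_1,\dots,Z_q$ as above, stopping when $\dim Z_q<3g$ or $q=\lfloor g/4\rfloor$. Put $M=40Ng$. Put $R=\sqrt M+1$ if $m=4$, and $R=2000N^2$ if $m\ge5$.

\smallskip
{\it Claim: if $y(i,q)\ge M$, then $y(i,j)\le R(j-i)$ for some $i<j\le q$.}

\smallskip
Assuming this, we can split off such intervals one after another, and get $y(0,q)\le Rq+M$. By (\ref{tower}), $\dim Z_0-\dim Z_q=O(Rg)$. Either $\dim Z_q<3g$, or $Z_q$ is an $m$-family in genus at most $4g/5$, to which the same argument applies. Summing a geometric series gives $\dim Z_0=O(Rg)$, which is the theorem.

Suppose that the claim fails for some $i$. In particular $y_{i+1}>R$. For $0<x\le M$ let $j(x)$ be the least $j$ with $y(i,j)\ge x$. Then
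\begin{equation}\label{time}
 i+1\le j(x)\le i+1+x/R,\qquad y(i,j(x))\le x+y_{j(x)}\le x+g.
\end{equation}

Let $m=4$. By (\ref{tower}) we have $\dim S_2(A_{i+1})>R\ge M/R+1$. So lemma \ref{window} gives $M-g\le y(i+1,j(M))\le10Ng$, a contradiction.

Let $m\ge5$. Put $K=80N^2$ and $\sigma_\nu=2^\nu N$, and let $\nu_0$ be the least $\nu$ with $8(N+1)\sigma_\nu>3g/4$. For large $g$ we have $2\le\nu_0\le N$ and
$$
 g/(22N)\le\sigma_{\nu_0}\le g/(5N).
$$
For $1\le\nu\le\nu_0$ put $j_\nu=j(K\sigma_\nu)$, so that $j_\nu\le i+1+\sigma_\nu/25$. We show by induction that $\Sigma_\nu(A_{j_\nu})$ is $\sigma_\nu$-spread.

Suppose first that $y_n\ge2\sigma_\nu$ for some $i<n\le j_\nu$. This is always so for $\nu=1$, with $n=i+1$. By (\ref{tower}), $\Sigma_1(A_n)=S_3(A_n)$ has dimension at least $2\sigma_\nu$. Hence $\Sigma_1(A_{j_\nu})$ is $\sigma_\nu$-spread, and so is $\Sigma_\nu(A_{j_\nu})$.

Otherwise $\nu\ge2$, and with $\sigma=\sigma_{\nu-1}$ all these $y_n$ are less than $4\sigma$. By (\ref{time}),
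$$
 y(j_{\nu-1},j_\nu)\ge(K-4)\sigma\ge2N\big(8(N+1)\sigma+4\sigma\big).
$$
So we can cut $2N$ consecutive blocks out of this interval, each with sum at least $8(N+1)\sigma$. The interval has length at most $\sigma/2$, and lemma \ref{double} completes the induction.

For $j=j_{\nu_0}$ we conclude that $\dim S_2(A_j)\ge g/(22N)$. By (\ref{time}) we have $j(M)-j\le g/(50N)$, so lemma \ref{window} gives $y(j,j(M))\le10Ng$. On the other hand
$$
 y(j,j(M))\ge M-K\sigma_{\nu_0}-g\ge23Ng.
$$
This contradiction proves the claim.
\end{proof}

By the heat equation, $(\partial^2\theta)_{\rm null}$ is the locus where an even theta constant vanishes together with its differential. For this and the other loci of \cite{gsm} we obtain the following.

\begin{cor}
Every component of $(\partial^2\theta)_{\rm null}$ of dimension greater than $Cg^{3/2}\sqrt{\log g}$ consists of ppavs with nontrivial endomorphisms. For $k\ge3$ the same holds for every component of $(\partial^k\theta)_{\rm null}$ of dimension greater than $Cg\log^2g$.
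\end{cor}

\begin{rem}
The products described in \cite{gsm} show that the assumption on endomorphisms cannot be dropped. The assumption $m\ge4$ is also necessary. For $g\ge5$ the locus $(\partial\theta)_{\rm null}$ contains the hyperelliptic Jacobians, and the very general one has endomorphism ring $\Z$. Since this locus is locally given by $g$ equations, a component containing them has dimension at least $g(g-1)/2$.
\end{rem}

\begin{rem}
The bounds are asymptotic, and say nothing for small $g$. The bound for $m=4$ is weaker because proposition \ref{step}(ii) then produces only double points, so there is no locus $\Sigma_1$ from which to start lemma \ref{double}.
\end{rem}

We know of no example in which the number of moduli grows faster than linearly, and we expect that there is none.

\begin{conj}
For $m\ge4$, every subvariety $Z$ as in theorem \ref{main} has dimension $O(g)$.
\end{conj}

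\begin{thebibliography}{99}
\bibitem{acz} Y. Andr\'e, P. Corvaja, U. Zannier, {\it The Betti map associated to a section of an abelian scheme}, with an appendix by Z. Gao, Invent. Math. 222 (2020).
\bibitem{am} A. Andreotti, A. Mayer, {\it On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
\bibitem{ax} J. Ax, {\it Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972).
\bibitem{cmop} S. Canning, S. Molcho, D. Oprea, R. Pandharipande, {\it Tautological projection for cycles on the moduli space of abelian varieties}, arXiv:2401.15768.
\bibitem{cks} E. Cattani, A. Kaplan, W. Schmid, {\it Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem{cg} C. Ciliberto, G. van der Geer, {\it Andreotti--Mayer loci and the Schottky problem}, Doc. Math. 13 (2008).
\bibitem{el} L. Ein, R. Lazarsfeld, {\it Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997).
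\bibitem{eg} T. Ekedahl, G. van der Geer, {\it Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties}, Duke Math. J. 129 (2005).
\bibitem{gao} Z. Gao, {\it Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).
\bibitem{gh} S. Grushevsky, K. Hulek, {\it Principally polarized semi-abelic varieties of small torus rank, and the Andreotti--Mayer loci}, arXiv:1103.1858.
\bibitem{gmst} S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, {\it Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.
\bibitem{gsm} S. Grushevsky, R. Salvati Manni, {\it The loci of abelian varieties with points of high multiplicity on the theta divisor}, arXiv:0805.4148.
\bibitem{ks} S. Keel, L. Sadun, {\it Oort's conjecture for $A_g\otimes\C$}, J. Amer. Math. Soc. 16 (2003).
\bibitem{ko} J. Koll\'ar, {\it Subadditivity of the Kodaira dimension: fibers of general type}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987).
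\bibitem{mp} F. Meng, M. Popa, {\it The generic vanishing conjecture and singularities of theta divisors}, arXiv:2611.24361.
\bibitem{mpt} N. Mok, J. Pila, J. Tsimerman, {\it Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).
\bibitem{mu} D. Mumford, {\it On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math. 997 (1983).
\end{thebibliography}
\end{document}
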